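\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\def\ZZ{{\mathbb Z}}
\def\QQ{{\mathbb Q}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GKdim}{GKdim}
\DeclareMathOperator{\gldim}{gldim}

\title{The Growth of Four-Dimensional Regular Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Gelfand-Kirillov dimension of an Artin-Schelter regular algebra is conjectured to equal its global dimension. We prove this for algebras of global dimension 4 generated in degree one, over any field, without assuming that the algebra is noetherian or a domain. It follows that every such algebra has one of the three resolution types found by Lu, Palmieri, Wu, and Zhang. We deduce these results from a theorem that does not involve the Gorenstein condition: if $A$ is generated in degree one, its trivial module has a finite free resolution, and $\GKdim(A)=2$, then $A$ has two generators, one quadratic relation, and global dimension 2. The main step is a study of the case of equality in Bergman's bound $\dim A_j\ge j+1$ by means of products of general linear forms. We also show that a Koszul algebra of polynomial growth and global dimension $d\le 4$ has Hilbert series $(1-t)^{-d}$.
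\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

\subsection{}
Artin and Schelter \cite{AS87} call a connected graded algebra, generated in degree one, \emph{regular} if it has finite global dimension, has polynomial growth, and satisfies a Gorenstein condition. These algebras serve as the homogeneous coordinate rings of non-commutative projective spaces. The definition involves two dimensions, the global dimension and the Gelfand-Kirillov dimension, and imposes no relation between them. One of the basic conjectures of the subject is that they are equal. Two others are that a regular algebra is noetherian and that it is a domain. All three hold in global dimension $\le 3$ by \cite{AS87}, \cite{ATV1}, and \cite{ATV2}. See \cite{Rog24} for a survey.

\subsection{}
In global dimension 4, Lu, Palmieri, Wu, and Zhang proved the equality for noetherian algebras, and showed that the minimal resolution of the trivial module then has one of three shapes \cite[Lem.~1.2, Prop.~1.4, Cor.~1.5]{LPWZ07}. Their list is the usual starting point for the classification of 4-dimensional regular algebras. We prove that it holds for all of them.

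\begin{theorem}\label{thm.main}
Let $A$ be an Artin-Schelter regular algebra of global dimension $4$, generated in degree one. Then $\GKdim(A)=4$, and $A$ is of one of the following types.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|c|c|c|c|}
\hline
type & generators & degrees of relations & $H_A(t)^{-1}$\\
\hline
$(14641)$ & $4$ & $2,2,2,2,2,2$ & $(1-t)^4$\\
\hline
$(13431)$ & $3$ & $2,2,3,3$ & $(1-t)^3(1-t^2)$\\
\hline
$(12221)$ & $2$ & $3,4$ & $(1-t)^2(1-t^2)(1-t^3)$\\
\hline
\end{tabular}
\end{center}
\end{theorem}

\subsection{}\label{ss.candidates}
What has to be excluded is $\GKdim(A)=2$. Two of the Hilbert series in question are
\begin{align}
\frac{1}{1-3t+4t^2-3t^3+t^4}
 &\;=\; 1+3t+5t^2+6t^3+6t^4+6t^5+7t^6+9t^7+\cdots, \label{eq.cand1}\\
\frac{1}{1-2t+2t^3-2t^5+t^6}
 &\;=\; 1+2t+4t^2+6t^3+8t^4+10t^5+11t^6+12t^7+12t^8+\cdots. \label{eq.cand2}
\end{align}
They would belong to an algebra with three generators and four quadratic relations, and to one with two generators and two cubic relations. Both have polynomial growth and the symmetry required by the Gorenstein condition, and both are compatible with Bergman's gap theorem. The first is pointed out in Ingalls's recent work on 4-dimensional Koszul regular algebras \cite[Rem.~3.1.2]{Ing26}, where it is the reason for assuming that there are four generators.

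For noetherian algebras and for domains one can appeal to the structure theory of algebras of quadratic growth begun by Artin and Stafford \cite{ASt95}. That theory does not apply here, because we do not know that $A$ has even one regular element of positive degree.

\subsection{}
We exclude GK-dimension 2 in every global dimension $\ge 3$, and without the Gorenstein condition.

\begin{theorem}\label{thm.two}
Let $A$ be a connected graded $k$-algebra, generated in degree one, whose trivial module has a finite resolution by finitely generated free modules. If $\GKdim(A)<3$, then $A$ is isomorphic to $k$, or $k[x]$, or $k\langle x,y\rangle/(f)$ where $f$ is homogeneous of degree two and is not a scalar multiple of the square of a linear form. In each case $\gldim(A)=\GKdim(A)$.
\end{theorem}

For monomial algebras of finite global dimension and polynomial growth, the equality of the two dimensions is a theorem of Anick \cite{An85}.

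\subsection{}
Write $h_j=\dim_k(A_j)$. Bergman proved that if the sequence $(h_j)$ is unbounded, then $h_j\ge j+1$ for all $j$; see the proof of his gap theorem in \cite[Ch.~2]{KL00}. In \S\ref{se.forms} we recover this bound by showing that, for general $x_1,\ldots,x_j\in A_1$, the inclusions
\[
A_j\;\supseteq\; x_1A_{j-1}\;\supseteq\; x_1x_2A_{j-2}\;\supseteq\;\cdots\;\supseteq\; kx_1\cdots x_j\;\supseteq\;0
\]
are all strict. This proof also controls the case of equality. If $A$ has zero socle and $h_j=j+1$ for some $j$, then $h_i=i+1$ for all $i\le j$ (Proposition \ref{prop.equality}). That disposes of \eqref{eq.cand1} and \eqref{eq.cand2}, in which $h_5=6$ and $h_{11}=12$, respectively.

In \S\ref{se.two} we show that equality occurs infinitely often whenever $A$ has GK-dimension 2 and its trivial module has a finite free resolution. Theorem \ref{thm.two} follows, and Theorem \ref{thm.main} is deduced from it in \S\ref{se.four}. In \S\ref{se.koszul} we apply Theorem \ref{thm.two} to Koszul algebras.

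\subsection{}
We do not prove that 4-dimensional regular algebras are noetherian or that they are domains. Generation in degree one, which is part of the setting of \cite{AS87} and \cite{LPWZ07}, is used in an essential way.

\section{Preliminaries}\label{se.prelims}

The facts in this section are standard. We include the short proofs.

\subsection{}
Throughout, $k$ is a field and $A=k\oplus A_1\oplus A_2\oplus\cdots$ is a graded $k$-algebra generated by $A_1$, with $\dim_k(A_1)<\infty$. We write
\[
h_j\;:=\;\dim_k(A_j)\qquad\hbox{and}\qquad H_A(t)\;:=\;\sum_{j\ge 0}h_jt^j,
\]
and put $h_j=0$ when $j<0$. The trivial module $A/A_{\ge 1}$ is denoted by $k$. The global dimension of $A$ is the length of the minimal graded free resolution of the left module $k$.

We say that $A$ is of {\sf type FL} if that resolution is finite and its terms are finitely generated. In that case $H_A(t)=p_A(t)^{-1}$ where
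\begin{equation}\label{eq.p}
p_A(t)\;:=\;\sum_{i,j}(-1)^i\dim_k\big(\Tor_i^A(k,k)_j\big)\,t^j\;\in\;\ZZ[t].
\end{equation}
Extending the base field does not change the dimension of any $A_j$ or $\Tor_i^A(k,k)_j$.

We say $A$ has {\sf zero socle} if $uA_1\ne 0$ for every non-zero $u\in A$.

\begin{lemma}\label{lem.socle}
If $A\ne k$ and $\gldim(A)<\infty$, then $A$ has zero socle.
\end{lemma}
\begin{proof}
Let $\partial:F_d\to F_{d-1}$, $d\ge 1$, be the last map in the minimal resolution of $k$, and let $e$ belong to a basis for $F_d$. If $uA_1=0$, then $\partial(ue)=u\partial(e)\in uA_{\ge1}F_{d-1}=0$. Since $\partial$ is injective, $u=0$.
\end{proof}

\subsection{The Hilbert function}

\begin{lemma}\label{lem.hilbert}
Suppose $A\ne k$ is of type FL and $\GKdim(A)<\infty$. Write $p_A(t)=(1-t)^\delta q(t)$ with $q(1)\ne 0$. Then $\delta\ge 1$ and
\begin{enumerate}
\item $q$ is a product of cyclotomic polynomials $\Phi_m$ with $m\ge 2$, so $q$ is monic and $q(1)$ is a positive integer;
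\item there are periodic functions $c_0,\ldots,c_{\delta-1}:\ZZ\to\QQ$ such that
\[
h_j\;=\;c_{\delta-1}(j)\,j^{\delta-1}+\cdots+c_1(j)\,j+c_0(j)\qquad\hbox{for all }j>-\deg(p_A),
\]
and the mean value of $c_{\delta-1}$ is $1/\big((\delta-1)!\,q(1)\big)$;
\item $\GKdim(A)=\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $D=\deg(p_A)$. Since $A\ne k$, $D\ge 1$.

(1) The series $H_A(t)$ converges for $|t|<1$, so $p_A$ has no zeros there. Hence $t^Dp_A(t^{-1})$ is a monic integer polynomial whose roots are non-zero and lie in the closed unit disc. By Kronecker's theorem they are roots of unity. Since $q(0)=1$, (1) follows.

(2) If $|\zeta|=1$ and $0<s<1$, then $|H_A(\zeta s)|\le H_A(s)$. Every pole of $H_A$ therefore has order $\le\delta$; in particular, $\delta\ge 1$. Expanding $1/p_A$ in partial fractions gives $h_j=g(j)$ for all $j\ge 0$, where
\[
g(j)\;:=\;\sum_{\zeta}g_\zeta(j)\,\zeta^{-j},\qquad j\in\ZZ.
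\]
Here $\zeta$ runs over the roots of $p_A$, and $g_\zeta$ is a polynomial whose degree is less than the multiplicity of $\zeta$. The leading term of $g_1$ is $j^{\delta-1}/\big((\delta-1)!\,q(1)\big)$, and $j\mapsto\zeta^{-j}$ has mean value zero if $\zeta\ne 1$. Thus $g$ has the required form. The $c_i$ are rational-valued because they can be found by interpolation on each residue class.

It remains to treat $-D<j<0$. Write $p_A=\sum p_it^i$. The identity $\sum_ip_i\,g(j-i)=0$ holds for all $j\in\ZZ$, and $\sum_ip_ih_{j-i}=0$ holds for all $j\ge 1$. Since $p_D\ne 0$, descending induction shows that $g(j-D)=h_{j-D}$ for all $j\ge 1$.

(3) By (2), $h_0+\cdots+h_j$ is asymptotic to $j^\delta/\big(\delta!\,q(1)\big)$.
\end{proof}

\subsection{Artin-Schelter regularity}

\begin{definition}
The algebra $A$ is {\sf Artin-Schelter regular} (AS-regular) of dimension $d$ if $\gldim(A)=d<\infty$, $\GKdim(A)<\infty$, $\Ext^i_A(k,A)=0$ for $i\ne d$, and $\Ext^d_A(k,A)\cong k(\ell)$ for some integer $\ell$.
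\end{definition}

By \cite[Prop.~3.1]{SZ97}, such an algebra is of type FL, and the dual of the minimal resolution of the left module $k$ is, up to a shift, the minimal resolution of the right module $k$. Therefore
\begin{equation}\label{eq.symmetry}
\dim_k\Tor_i^A(k,k)_j\;=\;\dim_k\Tor_{d-i}^A(k,k)_{\ell-j}
\end{equation}
for all $i$ and $j$.

\begin{lemma}\label{lem.parity}
If $A$ is AS-regular of dimension $d\ge 1$, then $\GKdim(A)\equiv d \pmod 2$.
\end{lemma}
\begin{proof}
By \eqref{eq.p} and \eqref{eq.symmetry}, $t^\ell p_A(t^{-1})=(-1)^dp_A(t)$. In the notation of Lemma \ref{lem.hilbert}, this says that $(-1)^\delta t^{\ell-\delta}q(t^{-1})=(-1)^dq(t)$. Now put $t=1$.
\end{proof}

\section{Products of general linear forms}\label{se.forms}

There are no homological hypotheses in this section. We assume that $k$ is infinite, so that finitely many non-empty Zariski-open subsets of a finite dimensional $k$-vector space always have a point in common.

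\subsection{The numbers $r(a,b)$}
For integers $a,b\ge 0$, define
\[
r(a,b)\;:=\;\max\big\{\dim_k(x_1\cdots x_aA_b)\;\big\vert\; x_1,\ldots,x_a\in A_1\big\}.
\]
Thus $r(0,b)=h_b$. The dimension of $x_1\cdots x_aA_b$ is the rank of a linear map $A_b\to A_{a+b}$ whose matrix depends polynomially on $(x_1,\ldots,x_a)$. The maximum is therefore attained on a non-empty open subset of $(A_1)^{\times a}$. Since $x_1\cdots x_{a+1}A_b\subseteq x_1\cdots x_aA_{b+1}$,
\begin{equation}\label{eq.weak}
r(a,b+1)\;\ge\; r(a+1,b).
\end{equation}

\begin{proposition}\label{prop.bounded}
If $r(a,b+1)=r(a+1,b)$ for some $a,b\ge 0$, then $h_j\le h_ah_b$ for all $j\ge a+b$.
\end{proposition}
\begin{proof}
Let $U\subseteq(A_1)^{\times(a+1)}$ be the non-empty open set on which $\dim_k(y_1\cdots y_{a+1}A_b)=r(a+1,b)$. For a point in $U$, the space $y_1\cdots y_aA_{b+1}$ contains $y_1\cdots y_{a+1}A_b$ and has dimension at most $r(a,b+1)$. By the hypothesis,
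\begin{equation}\label{eq.step}
y_1\cdots y_aA_{b+1}\;=\;y_1\cdots y_ay_{a+1}A_b\qquad\hbox{for all }(y_1,\ldots,y_{a+1})\in U.
\end{equation}

Fix $s\ge 0$. Choose $x_1,\ldots,x_{a+s}\in A_1$ such that
\begin{itemize}
\item $\dim_k(x_1\cdots x_aA_{b+s})=r(a,b+s)$, and
\item $(x_{i+1},\ldots,x_{i+a+1})\in U$ for $0\le i<s$.
\end{itemize}
This is possible because each of these finitely many conditions holds on a non-empty open set. For $0\le i<s$, apply \eqref{eq.step} to $(x_{i+1},\ldots,x_{i+a+1})$, then multiply on the left by $x_1\cdots x_i$ and on the right by $A_{s-i-1}$. Since $A$ is generated in degree one, the result is
\[
x_1\cdots x_{a+i}\,A_{b+s-i}\;=\;x_1\cdots x_{a+i+1}\,A_{b+s-i-1}.
\]
Together these equalities give $x_1\cdots x_aA_{b+s}=x_1\cdots x_{a+s}A_b$. Hence $r(a,b+s)\le h_b$.

The space $A_a$ has a basis $w_1,\ldots,w_{h_a}$ consisting of products of elements of $A_1$. Since $A_{a+b+s}=\sum_iw_iA_{b+s}$, we conclude that $h_{a+b+s}\le h_a\,r(a,b+s)\le h_ah_b$.
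\end{proof}

The last assertion in the next result is Bergman's.

\begin{corollary}\label{cor.strict}
Suppose the sequence $(h_j)$ is unbounded. Then, for all $a,b\ge 0$,
\begin{enumerate}
\item $r(a,b+1)>r(a+1,b)$, and
\item $r(a,b)\ge b+1$.
\end{enumerate}
In particular, $h_j\ge j+1$ for all $j\ge 0$.
\end{corollary}
\begin{proof}
Part (1) follows from \eqref{eq.weak} and Proposition \ref{prop.bounded}.

No $A_j$, $j\ge 0$, is zero, because all later components would then vanish too. Some product of $a+b$ elements of $A_1$ is therefore non-zero, so $r(a+b,0)=1$. By (1),
\[
r(a,b)\;>\;r(a+1,b-1)\;>\;\cdots\;>\;r(a+b,0)\;=\;1.
\]
This proves (2). The last assertion is the case $a=0$.
\end{proof}

\subsection{Equality in Bergman's bound}
We now use the case $a=1$ of Corollary \ref{cor.strict}(2).

\begin{proposition}\label{prop.equality}
Suppose $A$ has zero socle and the sequence $(h_j)$ is unbounded. If $h_j=j+1$ for some $j\ge 0$, then $h_i=i+1$ for all $0\le i\le j$.
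\end{proposition}
\begin{proof}
By Corollary \ref{cor.strict}(2), there is an element $x\in A_1$ such that $\dim_k(xA_j)\ge j+1=h_j$. Left multiplication by $x$ is therefore injective on $A_j$.

Let $0\le i\le j$ and let $u$ be a non-zero element of $A_i$. Because $A$ has zero socle, there is an element $v\in A_{j-i}$ such that $uv\ne 0$. Then $xuv\ne 0$, so $xu\ne 0$. Thus left multiplication by $x$ is injective on $A_i$, whence $r(1,i)=h_i$. By Corollary \ref{cor.strict}(1),
\[
h_{i+1}\;=\;r(0,i+1)\;>\;r(1,i)\;=\;h_i .
\]
Hence $1=h_0<h_1<\cdots<h_j=j+1$, and the result follows.
\end{proof}

\subsubsection{Remark}
The hypothesis on the socle is needed. The commutative ring $k[x,y,z]/(xz,yz,z^2)$ has Hilbert function $1,3,3,4,5,\ldots$.

\section{Algebras of GK-dimension at most two}\label{se.two}

In this section $k$ is again an arbitrary field.

\subsection{The Hilbert series}

\begin{proposition}\label{prop.series}
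If $A$ is of type FL and $\GKdim(A)=2$, then $H_A(t)=(1-t)^{-2}$.
\end{proposition}
\begin{proof}
After extending the base field we may assume that $k$ is infinite. By Lemma \ref{lem.hilbert}, $p_A=(1-t)^2q$. In particular, $\deg(p_A)\ge 2$. There are therefore functions $c_0,c_1:\ZZ\to\QQ$, with a common period $N$, such that
\begin{equation}\label{eq.quasi}
h_j\;=\;c_1(j)\,j+c_0(j)\qquad\hbox{for all }j\ge -1.
\end{equation}
The mean value of $c_1$ is $1/q(1)$, which is at most $1$.

Since $\GKdim(A)=2$, the sequence $(h_j)$ is unbounded. By Corollary \ref{cor.strict}, $h_j\ge j+1$ for all $j\ge 0$. Letting $j\to\infty$ in each residue class modulo $N$, we see that $c_1(j)\ge 1$ for all $j$. Because its mean value is at most $1$, $c_1$ is identically $1$.

Putting $j=-1$ in \eqref{eq.quasi} now gives $c_0(-1)=1$. Hence
\[
h_j\;=\;j+1\qquad\hbox{for all $j\ge 0$ such that }j\equiv-1\pmod N.
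\]
By Lemma \ref{lem.socle}, $A$ has zero socle. Applying Proposition \ref{prop.equality} to these arbitrarily large values of $j$ shows that $h_i=i+1$ for all $i\ge 0$.
\end{proof}

\subsection{Generators and relations}

\begin{proof}[Proof of Theorem \ref{thm.two}]
Suppose $A\ne k$. By Lemma \ref{lem.hilbert}, $\GKdim(A)$ is $1$ or $2$.

{\bf GK-dimension one.}
By Lemma \ref{lem.hilbert}(2), the sequence $(h_j)_{j\ge 0}$ is periodic with mean value $1/q(1)\le 1$. By Lemma \ref{lem.socle}, none of its terms is zero. Hence $h_j=1$ for all $j\ge 0$, and $A\cong k[x]$.

{\bf GK-dimension two.}
By Proposition \ref{prop.series}, $V:=A_1$ has dimension $2$ and the kernel of $V\otimes V\to A_2$ is spanned by a single non-zero element $f$.

For $i\ge 2$, the diagonal part of $\Tor^A(k,k)$ is
\[
\Tor^A_i(k,k)_i\;\cong\;\bigcap_{a+b=i-2}V^{\otimes a}\otimes kf\otimes V^{\otimes b}.
\]
This is immediate from the bar complex; see \cite[Ch.~1, \S3]{PP05}. If $f$ were a scalar multiple of $x\otimes x$, this space would contain $x^{\otimes i}$ for every $i$, and $A$ would have infinite global dimension. Thus $f$ is not a scalar multiple of a square, even over an algebraic closure of $k$.

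Let $B=TV/(f)$. To prove that the surjection $B\to A$ is an isomorphism it suffices to show that $\dim_k(B_j)\le j+1$, and for this we may assume $k$ is algebraically closed. View $f$ as a bilinear form on $V^*$. Choose a basis $\{\xi,\eta\}$ for $V^*$ such that $f(\eta,\eta)=0$, and let $\{x,y\}$ be the dual basis. Then
\[
f\;=\;\alpha x^2+\beta xy+\gamma yx,
\]
and $(\beta,\gamma)\ne(0,0)$ by the previous paragraph. If $\gamma\ne 0$, then $yx$ is a linear combination of $xy$ and $x^2$ in $B$, so the monomials $x^ay^b$ span $B$. If $\beta\ne 0$, the monomials $y^bx^a$ span $B$ for the same reason. In both cases $\dim_k(B_j)\le j+1$, so $A\cong B$.

It follows that there is an exact sequence $A(-2)\to A(-1)^2\to A\to k\to 0$. The kernel of the left-most map has Hilbert series $(1-2t+t^2)H_A(t)-1=0$. Hence $\gldim(A)=2$.
\end{proof}

\begin{corollary}\label{cor.lower}
Let $A$ be AS-regular of dimension $d\ge 3$. Then $\GKdim(A)\ge 3$. If $d$ is even, then $\GKdim(A)\ge 4$.
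\end{corollary}
\begin{proof}
Combine Theorem \ref{thm.two} and Lemma \ref{lem.parity}.
\end{proof}

\section{Regular algebras of dimension four}\label{se.four}

Let $A$ be AS-regular of dimension $4$. Once Corollary \ref{cor.lower} is available, Theorem \ref{thm.main} follows from a Hilbert series calculation that is essentially the one in \cite[\S1]{LPWZ07}. We give it in full to make clear that it needs no further hypothesis on $A$.

\subsection{The minimal resolution}
Let $n=h_1$. By \eqref{eq.symmetry}, the minimal resolution of $k$ has the form
\[
0\to A(-\ell)\to A(-\ell+1)^n\to\bigoplus_{i=1}^mA(-b_i)\to A(-1)^n\to A\to k\to 0,
\]
where $m\ge 1$ and the multiset $\{b_1,\ldots,b_m\}$ is invariant under $b\mapsto\ell-b$. The $b_i$ are the degrees of a minimal set of relations, so $b_i\ge 2$. By the symmetry,
\begin{equation}\label{eq.range}
2\;\le\; b_i\;\le\;\ell-2\qquad\hbox{for all }i.
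\end{equation}
In particular, $\ell\ge 4$. By \eqref{eq.p},
\begin{equation}\label{eq.p4}
p_A(t)\;=\;1-nt+\sum_{i=1}^mt^{b_i}-nt^{\ell-1}+t^\ell.
\end{equation}

\subsection{The three types}

\begin{proof}[Proof of Theorem \ref{thm.main}]
{\bf Step 1: The GK-dimension.}
By \eqref{eq.range}, the sequence of non-zero coefficients in \eqref{eq.p4} changes sign exactly four times. By Descartes' rule of signs, $1$ is a root of $p_A$ of multiplicity at most $4$. Thus $\GKdim(A)\le 4$ by Lemma \ref{lem.hilbert}. The reverse inequality is Corollary \ref{cor.lower}.

{\bf Step 2: An identity for the degrees.}
Since $p_A(1)=0$, $m=2n-2$. Hence $n\ge 2$. By Step 1, $(1-t)^4$ divides $p_A$, so $\big(2t\frac{d}{dt}-\ell\big)^2p_A$ vanishes at $t=1$. In other words,
\[
2\ell^2-2n(\ell-2)^2+\sum_{i=1}^{2n-2}(2b_i-\ell)^2\;=\;0.
\]
Substituting $(2b-\ell)^2=(\ell-4)^2-4(b-2)(\ell-b-2)$ and simplifying, we obtain
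\begin{equation}\label{eq.degrees}
\sum_{i=1}^{2n-2}(b_i-2)(\ell-b_i-2)\;=\;4-2(n-2)(\ell-3).
\end{equation}
By \eqref{eq.range}, the left-hand side is non-negative. Therefore $(n-2)(\ell-3)\le 2$, and $n\le 4$.

{\bf Step 3: The solutions.}
If $n=4$, then $\ell=4$, all six $b_i$ equal $2$, and $p_A=(1-t)^4$.

If $n=3$, then $\ell$ is $4$ or $5$. When $\ell=4$ the two sides of \eqref{eq.degrees} are $0$ and $2$, so $\ell=5$. By \eqref{eq.range} and the symmetry, the $b_i$ are $2,2,3,3$. Thus
\[
p_A\;=\;1-3t+2t^2+2t^3-3t^4+t^5\;=\;(1-t)^3(1-t^2).
\]

If $n=2$, then $b_1+b_2=\ell$ and \eqref{eq.degrees} becomes $(b_1-2)(b_2-2)=2$. Hence $\{b_1,b_2\}=\{3,4\}$, $\ell=7$, and
\[
p_A\;=\;1-2t+t^3+t^4-2t^6+t^7\;=\;(1-t)^2(1-t^2)(1-t^3).\qedhere
\]
\end{proof}

\section{Koszul algebras}\label{se.koszul}

Recall that $A$ is {\sf Koszul} if $\Tor_i^A(k,k)_j=0$ whenever $j\ne i$. The next result does not assume the Gorenstein condition.

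\begin{theorem}\label{thm.koszul}
Let $A$ be a Koszul algebra of finite GK-dimension and global dimension $d\le 4$. Then $H_A(t)=(1-t)^{-d}$. In particular, $A$ has $d$ generators and $\binom d2$ relations.
\end{theorem}
\begin{proof}
We may assume $A\ne k$. Since $\Tor_i^A(k,k)_i$ embeds in $A_1^{\otimes i}$, $A$ is of type FL. By \eqref{eq.p}, $p_A$ has degree $d$ and its leading coefficient has sign $(-1)^d$. By Lemma \ref{lem.hilbert}, $p_A=(1-t)^\delta q$ where $q$ is monic and $\delta=\GKdim(A)$. Hence $\delta\le d$ and $\delta\equiv d\pmod 2$.

If $\delta<d$, then $\delta\le d-2\le 2$, and Theorem \ref{thm.two} gives the contradiction $\delta=d$. Therefore $\delta=d$ and $q=1$.
\end{proof}

\subsection{}
In particular, the hypothesis in \cite[Prop.~3.1.1]{Ing26} that a 4-dimensional Koszul regular algebra has four generators always holds.

\subsection{}
The quadratic dual of a Koszul regular algebra with Hilbert series \eqref{eq.cand1} would be a quadratic Frobenius algebra with Hilbert series $1+3t+4t^2+3t^3+t^4$. Such Frobenius algebras exist: the 12-dimensional algebra of Fomin and Kirillov \cite{FK99} is one. Roos proved that it is not Koszul \cite{Roos99}. By Theorem \ref{thm.koszul} and Koszul duality, no algebra with that Hilbert series is Koszul.

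\end{document}
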